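\documentclass{article}
\usepackage{geometry,amssymb,amsmath,amsthm}
\newtheorem{proposition}{Proposition}[section]
\newtheorem{theorem}[proposition]{Theorem}
\newtheorem{lemma}[proposition]{Lemma}
\newtheorem{remark}[proposition]{Remark}
\numberwithin{equation}{section}
\newcommand{\eps}{\varepsilon}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\tor}{\mathbb T^2}
\newcommand{\E}{\mathcal E}
\newcommand{\A}{\mathcal A}
\newcommand{\bext}{b_{\rm ext}}
\newcommand{\Grad}{G_{\rm rad}}

\title{Surface tension and symmetry of minimizers\\ for 2D type-I superconductors}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Cosenza, Goldman and Zilio proved that the 2D Ginzburg-Landau energy of a type-I superconductor $\Gamma$-converges to a multiple of the perimeter. They conjectured that the constant is the energy of the one dimensional normal/superconducting transition. We prove this for every $\kappa\in(0,1/\sqrt2)$, through a calibration which holds before passing to the limit, and we show that the planar transition is the only optimal periodic one. Combining the calibration with a symmetrization, we also prove that, for every such $\kappa$ and every degree, the radial vortex is the unique global minimizer in the plane, up to translations and changes of gauge.
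\end{abstract}
\noindent{\footnotesize\textbf{AMS-Subject Classification}. 35Q56, 49J45, 35B06, 82D55}

\section{Introduction}
In the Ginzburg-Landau theory, a superconductor is described by a complex order parameter $u$, of modulus $\rho$, and by a potential $A$ for the magnetic field $B=\nabla\times A$. The material is of type I when the Ginzburg-Landau parameter $\kappa$ is smaller than $1/\sqrt2$. Normal and superconducting regions are then separated by walls of positive energy. This surface tension governs the flux patterns studied in \cite{COS} and, for $\kappa\to0$, in \cite{CGOS}. It is traditionally computed by assuming that the wall is one dimensional. The resulting system of ODEs has a unique solution, which is monotone \cite{CHMO}, and which also describes the edge of radial vortices of large degree \cite{AS}. These results do not exclude that a wall with a two dimensional structure, for instance one containing vortices, has less energy.

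For fixed $\kappa\in(0,1/\sqrt2)$, Cosenza, Goldman and Zilio \cite{CGZ} studied the functional
\begin{equation}\label{e:E}
\E_\eps(u,A,\Omega)=\int_\Omega \eps\left((1-\mu)|\nabla_{\alpha A}u|^2+\mu|\mathcal D^3_{\alpha A}u|^2\right)+\frac1\eps\Big(B-\frac{1-\rho^2}{\sqrt2}\Big)^2dx .
\end{equation}
Here $\mu=\kappa\sqrt2\in(0,1)$, $\alpha=\kappa^{-1}\eps^{-2}$, $\nabla_au=\nabla u-iau$ and $\mathcal D^3_au=(\nabla_au)_2-i(\nabla_au)_1$. They proved that on the torus $\E_\eps$ $\Gamma$-converges to $\sigma_\kappa P(\{\rho=0\},\tor)$. The constant is defined by a cell problem on $Q_1=(-1/2,1/2)^2$:
\begin{equation}\label{e:cell}
\sigma_\kappa=\inf\Big\{\liminf_n\E_{\eps_n}(u_n,A_n,Q_1):\ \eps_n\to0,\ (\rho_n,\sqrt2B_n)\to(\chi_{\{x_1<0\}},\chi_{\{x_1>0\}})\text{ in }L^2\Big\}.
\end{equation}
For $\eps=1$, $u=\rho(x_1)$ and $A=(0,-\kappa v(x_1))$, the integrand of \eqref{e:E} is
\begin{equation}\label{e:i}
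\iota(\rho,v)=\rho'^2+\rho^2v^2-2\mu\rho\rho'v+\tfrac12(\mu v'+1-\rho^2)^2 .
\end{equation}
The one dimensional surface tension is
\begin{equation}\label{e:1d}
\sigma^{1d}_\kappa=\inf\Big\{I(\rho,v)=\int_\R\iota(\rho,v)\,dt:\ \rho,v\in H^1_{\rm loc}(\R),\ \rho(-\infty)=0,\ \rho(+\infty)=1\Big\}.
\end{equation}
It is conjectured in \cite{CGZ} that $\sigma_\kappa=\sigma_\kappa^{1d}$ and that the optimal transition is one dimensional. We prove both statements in the whole type-I range. The classes $\A(\Omega)$ and $\A_\eps$ below are those of \cite{CGZ}, see Section \ref{s:model}. On $\A_\eps$ we write $\E_\eps(u,A)=\E_\eps(u,A,Q_1)$.

\begin{theorem}\label{t:main}
Let $\kappa\in(0,1/\sqrt2)$. Then
\begin{equation}\label{e:formula}
\sigma_\kappa=\sigma^{1d}_\kappa=\max_H\int_0^1\sqrt{\Big(2-\frac{\kappa^2H'(s)^2}{s^2}\Big)\big((1-s^2)^2-H(s)^2\big)}\,ds,
\end{equation}
where $H$ ranges over the Lipschitz functions with $H(0)=1$, $|H(s)|\le1-s^2$ and $|H'(s)|\le\sqrt2s/\kappa$. There is a Lipschitz increasing bijection $\Phi:[0,1]\to[0,\sigma_\kappa^{1d}]$ such that, for \emph{every} $\eps>0$ and $(u,A)\in\A_\eps$,
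\begin{equation}\label{e:sharp}
\E_\eps(u,A)\ge\int_{\tor}|\nabla\Phi(\rho)|\,dx .
\end{equation}
Moreover, for $0<\bext<\kappa/\sqrt2$ and $\eps_n\to0$ the following holds.
\begin{enumerate}
\item If $(u_n,A_n)\in\A_{\eps_n}$ has bounded energy, then along a subsequence
\begin{equation}\label{e:conv}
\rho_n\to1-\chi_E\quad\text{and}\quad\sqrt2B_n\to\chi_E\quad\text{in }L^2(\tor)
\end{equation}
for some set $E$ of finite perimeter.
\item If $(u_n,A_n)\in\A_{\eps_n}$ satisfies \eqref{e:conv}, then $\liminf_n\E_{\eps_n}(u_n,A_n)\ge\sigma_\kappa^{1d}P(E,\tor)$.
\item If $\eps_n^{-2}\kappa^{-2}\bext\in2\pi\Z$, and $E$ has finite perimeter and $|E|=\sqrt2\bext/\kappa$, then some sequence $(u_n,A_n)\in\A_{\eps_n}$ satisfies \eqref{e:conv} and $\limsup_n\E_{\eps_n}(u_n,A_n)\le\sigma_\kappa^{1d}P(E,\tor)$.
\end{enumerate}
\end{theorem}

Items 1--3 with the implicit constant $\sigma_\kappa$ are the main theorem of \cite{CGZ}; our proof does not rely on it. The new statements are \eqref{e:formula} and \eqref{e:sharp}.

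\begin{remark}
The one dimensional integrand displayed at the end of \cite[Section 5]{CGZ} omits the cross term of \eqref{e:i}, which comes from $\mathcal D^3$ and reads $2\sqrt2\rho\dot\rho A$ in the variables used there. This term is needed for the identification with $\E_1$ made in that remark, and for agreement with \cite{CHMO}. We understand the conjecture with the term restored. The additional conditions at infinity imposed in \cite{CGZ} are satisfied by the minimizer of \eqref{e:1d}, up to a reflection, and so they do not change the infimum.
\end{remark}

The next two results are exact. By scaling we state them for $\eps=1$. Let $(\rho_0,v_0)$ be the minimizer of \eqref{e:1d} given by Proposition \ref{p:profile}.

\begin{theorem}\label{t:wall}
Let $\kappa\in(0,1/\sqrt2)$ and $L>0$. Let $(u,A)\in\A(\R^2)$ be gauge equivalent to its translate by $Le_2$, and assume that $\frac1L\int_0^L\rho(x_1,x_2)\,dx_2$ tends to $0$ as $x_1\to-\infty$ and to $1$ as $x_1\to+\infty$. Then
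\[
\E_1(u,A,\R\times(0,L))\ge\sigma^{1d}_\kappa L .
\]
Equality holds if and only if $(u,A)$ is gauge equivalent to a translate of $\big(\rho_0(x_1),(0,-\kappa v_0(x_1))\big)$.
\end{theorem}

In the plane, the isoperimetric inequality suggests that a given flux gathers in a disc as $\eps\to0$. In fact minimizers are radial for every $\eps$. For an integer $N\ge1$, let $\mathcal C_N$ be the set of $(u,A)\in\A(\R^2)$ with flux $\kappa^{-1}\int B=2\pi N$ (see Section \ref{s:plane}) and finite Ginzburg-Landau, or abelian Higgs, energy
\[
G(u,A)=\int_{\R^2}|\nabla_{A/\kappa}u|^2+B^2+\tfrac12(1-\rho^2)^2\,dx .
\]
On this class $\E_1(u,A,\R^2)=G(u,A)-2\pi\mu N$.

\begin{theorem}\label{t:vortex}
Let $\kappa\in(0,1/\sqrt2)$ and $N\ge1$. Then $G$ attains its minimum on $\mathcal C_N$. The minimizer is unique up to translations and changes of gauge, and in polar coordinates it has the form
\begin{equation}\label{e:ansatz}
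u=f(r)e^{iN\theta},\qquad A=\kappa\,\frac{N-m(r)}r\,e_\theta .
\end{equation}
\end{theorem}

\begin{remark}
The expectation that type-I vortices bind into a single radial vortex goes back at least to Jaffe and Taubes \cite{JT}. Radial vortices exist \cite{BC}, are linearly stable for $\kappa<1/\sqrt2$ \cite{GS}, and were recently shown to be unique among radial solutions \cite{Mu}. We do not know of an earlier proof of their global minimality for all $N$ and all $\kappa<1/\sqrt2$. The range is optimal: for $\kappa=1/\sqrt2$ there is a $2N$-parameter family of minimizers \cite{T}, and for $\kappa>1/\sqrt2$ and $N\ge2$ the radial vortex is unstable \cite{GS}.
\end{remark}

We now describe the proofs. In the one dimensional wall the magnetic field is a function of the density, $\sqrt2B=H(\rho)$. We use $H$ to build a null Lagrangian. Subtracting it from the energy density of an arbitrary configuration leaves two squares and a scalar Modica-Mortola density in $\rho$, with no loss for the wall. The coefficients of this scalar density are positive exactly when $\rho_0'>\rho_0v_0$, and we show that this inequality follows from $\kappa<1/\sqrt2$. For Theorem \ref{t:vortex} the null Lagrangian is chosen depending on the competitor. After symmetrization this gives a lower bound by a radial functional which is smaller than the true one. The main step is to show that the two agree at every minimizer of the smaller functional.

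The null Lagrangian is a weighted form of the identity of Bogomol'nyi \cite{Bo}. Testing that identity against a function of $\rho$ is an idea of \cite[Lemma 6.5]{CGOS}, used in \cite{CGZ} to get a Modica-Mortola bound with a non-sharp constant. Identities built from the expected minimizer were used for surface superconductivity in \cite{CR} and, in a form closer to ours, for chiral skyrmions in \cite{D}. We do not treat three dimensional samples, nor entire local minimizers which are neither periodic nor of finite energy.

Section \ref{s:prel} contains the setting and the weighted identity. In Section \ref{s:cal} we construct the calibration. Section \ref{s:liminf} gives compactness and the lower bound, Section \ref{s:char} identifies $\sigma_\kappa$ and proves Theorem \ref{t:wall}, and Section \ref{s:limsup} gives the upper bound. Theorem \ref{t:vortex} is proved in Section \ref{s:plane}.

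\section{Preliminaries}\label{s:prel}
\subsection{Notation}
We write $\tor=\R^2/\Z^2$, $\nabla^\perp=(-\partial_2,\partial_1)$ and $\nabla\times F=\partial_1F_2-\partial_2F_1$. The symbol $\lesssim$ denotes an inequality up to a constant depending on $\kappa$. We use the chain rule for Lipschitz functions of a scalar Sobolev function, and the fact that the gradient of the latter vanishes a.e.\ on the preimage of a null set.

\subsection{The 2D model}\label{s:model}
The class $\A(\Omega)$ consists of the pairs $(u,A)\in H^1_{\rm loc}(\Omega;\mathbb C)\times L^2_{\rm loc}(\Omega;\R^2)$ with $\rho\le1$ and $B\in L^2_{\rm loc}(\Omega)$. The competitors in \eqref{e:cell} belong to $\A(Q_1)$. A change of gauge is a map $(u,A)\mapsto(ue^{i\varphi},A+\alpha^{-1}\nabla\varphi)$ with $\varphi\in H^1_{\rm loc}$. The class $\A_\eps$ consists of the elements of $\A(\R^2)$ which are gauge equivalent to their $\Z^2$-translates and satisfy $\int_{Q_1}B=\bext/\kappa$. The constraint $\rho\le1$ is no restriction in Theorem \ref{t:vortex}: if it fails, replacing $u$ by $u/\max\{1,\rho\}$ strictly lowers $G$.

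We set
\[
a=\alpha A,\qquad b=\nabla\times a,\qquad h=\sqrt2B=\mu\eps^2b,\qquad w=\rho^{-1}\operatorname{Im}(\bar u\nabla_au),
\]
with $w=0$ on $\{\rho=0\}$. Almost everywhere, $\nabla_au=\frac u\rho(\nabla\rho+iw)$ on $\{\rho>0\}$ and $\nabla_au=0$ on $\{\rho=0\}$. Hence $|\nabla_au|^2=|\nabla\rho|^2+|w|^2$ and $|\mathcal D^3_au|=|w-\nabla^\perp\rho|$. The integrand of \eqref{e:E} is therefore
\begin{equation}\label{e:dens}
e_\eps=\eps\big(|\nabla\rho|^2+|w|^2-2\mu\nabla^\perp\rho\cdot w\big)+\frac1{2\eps}(h-1+\rho^2)^2 .
\end{equation}
In particular $e_\eps\ge(1-\mu)\eps(|\nabla\rho|^2+|w|^2)$.

\begin{lemma}\label{l:null}
Let $(u,A)\in\A(\Omega)$, let $q$ be a bounded Borel function on $[0,1]$, and set $g(s)=\int_0^s2\tau q(\tau)\,d\tau$. The field $F=g(\rho)w/\rho$, extended by zero on $\{\rho=0\}$, satisfies $|F|\le\sup|q|\,|w|$ and
\begin{equation}\label{e:null}
\nabla\times F=2q(\rho)\nabla^\perp\rho\cdot w-g(\rho)b\qquad\text{in }\mathcal D'(\Omega).
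\end{equation}
\end{lemma}
\begin{proof}
The bound follows from $|g(s)|\le\sup|q|\,s^2$. The identity is local and gauge invariant. On a ball we can write $a=\nabla^\perp\psi+\nabla\varphi$ with $\psi\in H^2$ and $\varphi\in H^1$, so we may assume $a\in H^1$.

Suppose first that $q$ is smooth and vanishes near $0$. If $u$ and $a$ are smooth, then $F$ vanishes near the zeros of $u$. Elsewhere $u=\rho e^{i\theta}$ locally and $F=g(\rho)(\nabla\theta-a)$, so \eqref{e:null} is the Leibniz rule. For general $u$ and $a$ we mollify. Both sides pass to the limit because
\[
F=\frac{g(\rho)}{\rho^2}\operatorname{Im}(\bar u\nabla_au),\qquad\nabla^\perp\rho\cdot w=\operatorname{Im}\big(\overline{(\nabla_au)_1}(\nabla_au)_2\big).
\]
Finally, the set of $q$ for which \eqref{e:null} holds is closed under bounded pointwise convergence on $(0,1]$, by dominated convergence. It therefore contains all bounded Borel functions.
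\end{proof}

\begin{lemma}\label{l:gauge}
Two elements of $\A(\R^2)$ with the same $\rho$, $w$ and $b$ are gauge equivalent, provided $\rho$ is continuous and positive outside at most one point.
\end{lemma}
\begin{proof}
Since the fields $b$ agree, after a change of gauge the potentials agree. On the connected set $\{\rho>0\}$, both $u/\rho$ and $\hat u/\rho$ solve $\nabla z=i(a+w/\rho)z$. Their quotient is thus a constant of modulus one.
\end{proof}

\section{The one dimensional profile and the calibration}\label{s:cal}
Existence and monotonicity of the wall are known \cite{CHMO}. We include a short variational proof, since we need minimality and, above all, the inequality \eqref{e:key}.

\begin{proposition}\label{p:profile}
The infimum \eqref{e:1d} is attained by a smooth pair $(\rho_0,v_0)$ with $0<\rho_0<1$, $v_0>0$ and $v_0(+\infty)=0$. The function $h_0=-\mu v_0'$ decreases from $1$ to $0$, and
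\begin{equation}\label{e:ode}
\mu h_0'=-2\rho_0^2v_0,\qquad\rho_0'^2-\rho_0^2v_0^2=\tfrac12\big((1-\rho_0^2)^2-h_0^2\big),
\end{equation}
\begin{equation}\label{e:key}
\rho_0'>\rho_0v_0,\qquad0<h_0<1-\rho_0^2 .
\end{equation}
\end{proposition}
\begin{proof}
\emph{Step 1: existence.} Let $Z=\mu v'+1-\rho^2$. The infimum is finite (take $\rho$ piecewise affine, vanishing for $t\le0$ and equal to $1$ for $t\geq 1$, and $v=(-t)_+/\mu$). The energy $I$ controls the $L^2$ norms of $\rho'$, $\rho v$ and $Z$. Moreover
\begin{equation}\label{e:i2}
\iota=\rho'^2+\rho^2v^2+\tfrac12(1-\rho^2)^2+\tfrac{\mu^2}2v'^2+\mu\big((1-\rho^2)v\big)' .
\end{equation}
Replacing $\rho$ by $|\rho|$ does not change $I$. By \eqref{e:i2}, replacing it further by $\min\{\rho,1\}$ does not increase $I$, since $(\rho^2-1)_+v$ vanishes near $-\infty$ and is square integrable. So we may assume $0\le\rho\le1$. Next,
\[
\rho^2(1-\rho^2)^2=\rho^2(1-\rho^2)Z+\mu(2-4\rho^2)\rho'\rho v-\mu\big(\rho^2(1-\rho^2)v\big)' .
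\]
Integrating between points tending to $\pm\infty$ along which $\rho v\to0$, and using Young's inequality, we get $\int\rho^2(1-\rho^2)^2\lesssim I$.

Take a minimizing sequence. Translate it so that $t\mapsto\int_0^t(\rho_n-\frac12)$, which tends to $+\infty$ at both ends, is minimal at $0$. Then $\rho_n(0)=\frac12$ and
\begin{equation}\label{e:center}
\int_{-T}^0(\rho_n-\tfrac12)\le0\le\int_0^T(\rho_n-\tfrac12)\qquad\text{for all }T>0 .
\end{equation}
Since $\rho_n\ge\frac14$ on a fixed interval around $0$, the pair $(\rho_n,v_n)$ is bounded in $H^1_{\rm loc}$. A weak limit $(\rho,v)$ satisfies $I(\rho,v)\le\sigma^{1d}_\kappa$ by lower semicontinuity. As $\rho'$ and $\rho(1-\rho^2)$ are in $L^2$, the limits $\rho(\pm\infty)$ exist and belong to $\{0,1\}$. By \eqref{e:center}, $\rho(-\infty)=0$ and $\rho(+\infty)=1$. Thus $(\rho,v)$ is a minimizer.

\emph{Step 2: the equations.} By \eqref{e:i2}, the minimizer is a smooth solution of
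\[
\rho''=\rho(v^2-1+\rho^2),\qquad\mu^2v''=2\rho^2v .
\]
Since $Z\in L^2$ and $\rho(-\infty)=0$, we have $v(-\infty)=+\infty$. The function $v^2$ is convex and integrable near $+\infty$, so it is nonincreasing and tends to $0$. If $v$ vanished at a point it would vanish on a half-line, and then everywhere. Hence $v>0$.

A zero of $\rho$ would be a double zero and would force $\rho\equiv0$. At a point where $\rho=1$ we would have $\rho''>0$, which is impossible at a maximum. So $0<\rho<1$ and $v$ is strictly convex. It follows that $h=-\mu v'$ decreases to $0$, and $h(-\infty)=1$ because $Z=1-\rho^2-h\in L^2$. The two sides of the second identity in \eqref{e:ode} have the same derivative, and letting $t\to+\infty$ shows that they are equal.

\emph{Step 3: proof of \eqref{e:key}.} We have $Z(\pm\infty)=0$ and
\[
Z'=-2\rho\Big(\rho'-\frac{\rho v}\mu\Big),\qquad\rho'^2-\rho^2v^2=\tfrac12Z\,(1-\rho^2+h).
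\]
At a critical point of $Z$, the first identity gives $\rho'=\rho v/\mu>\rho v$, because $\mu<1$. The second one then gives $Z>0$. So $Z$ has no nonpositive minimum, and $Z>0$ on $\R$. Consequently $|\rho'|>\rho v>0$ everywhere, and the limits of $\rho$ force $\rho'>0$.
\end{proof}

We call $H$ \emph{admissible} if it is a competitor in \eqref{e:formula}. For such $H$ we set
\[
p(s)=-\frac{\mu H'(s)}{2s},\qquad W(s)=\tfrac12\big((1-s^2)^2-H(s)^2\big),\qquad\Phi_H(s)=2\int_0^s\sqrt{(1-p^2)W}\,d\tau .
\]
We choose a Borel representative of $p$ with $|p|\le1$. Then $W\ge0$, and $\Phi_H(1)$ is the integral in \eqref{e:formula}.

\begin{proposition}\label{p:cal}
Let $H$ be admissible, $\eps>0$ and $(u,A)\in\A(\Omega)$. With $p$, $W$ and $H$ evaluated at $\rho$,
\begin{equation}\label{e:cal}
e_\eps=\eps(1-p^2)|\nabla\rho|^2+\frac W\eps+\eps|w-p\nabla^\perp\rho|^2+\frac{(h-H)^2}{2\eps}+\eps\nabla\times F,
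\end{equation}
where $F=\mu(1-\rho^2-H)w/\rho$ satisfies $|F|\le2|w|$. In particular
\begin{equation}\label{e:cal2}
e_\eps\ge|\nabla\Phi_H(\rho)|+\eps\nabla\times F .
\end{equation}
\end{proposition}
\begin{proof}
Apply Lemma \ref{l:null} with $q=p-\mu$, for which $g(s)=\mu(1-s^2-H(s))$. Since $h=\mu\eps^2b$, we obtain
\[
\eps\nabla\times F=2\eps(p-\mu)\nabla^\perp\rho\cdot w-\eps^{-1}(1-\rho^2-H)h .
\]
Subtracting this from \eqref{e:dens} gives
\[
e_\eps-\eps\nabla\times F=\eps\big(|\nabla\rho|^2+|w|^2-2p\nabla^\perp\rho\cdot w\big)+\frac1{2\eps}\big(h^2-2hH+(1-\rho^2)^2\big).
\]
Completing the squares in $w$ and $h$ yields \eqref{e:cal}. Young's inequality yields \eqref{e:cal2}.
\end{proof}

Since $\rho_0$ is a diffeomorphism of $\R$ onto $(0,1)$, we can define $H_0$ and $k$ on $[0,1]$ by
\[
H_0(\rho_0)=h_0,\qquad k(\rho_0)=\rho_0',\qquad H_0(0)=1,\qquad H_0(1)=k(0)=k(1)=0 .
\]
By \eqref{e:ode} and \eqref{e:key}, $H_0$ is admissible, and the associated functions satisfy
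\begin{equation}\label{e:opt}
p(\rho_0)=\frac{\rho_0v_0}{\rho_0'}\in(0,1),\qquad W=(1-p^2)k^2,\qquad\Phi_{H_0}'=2(1-p^2)k>0\ \text{ on }(0,1).
\end{equation}
Let us apply Proposition \ref{p:cal} with $\eps=1$ to the planar wall, for which $w=\rho_0v_0e_2$. For any admissible $H$ we find $\iota(\rho_0,v_0)\ge\Phi_H(\rho_0)'+F_2'$ with $F_2\in L^2(\R)$. By \eqref{e:opt}, equality holds for $H=H_0$. Integrating between points tending to $\pm\infty$ along which $F_2\to0$, we obtain
\begin{equation}\label{e:dual}
\sigma^{1d}_\kappa=\Phi_{H_0}(1)=\max_H\Phi_H(1).
\end{equation}
This is the second equality in \eqref{e:formula}. In Sections \ref{s:liminf} and \ref{s:char} we take $H=H_0$ and $\Phi=\Phi_{H_0}$.

\section{Compactness and $\Gamma$-$\liminf$ inequality}\label{s:liminf}
\begin{proof}[Proof of \eqref{e:sharp} and of Theorem \ref{t:main}, items 1 and 2]
For $(u,A)\in\A_\eps$ the field $F$ is periodic, so its curl has zero integral over $\tor$. Thus \eqref{e:cal2} gives \eqref{e:sharp}, and \eqref{e:cal} gives $\int W(\rho)\le\eps\E_\eps(u,A)$.

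Along a sequence of bounded energy, $\Phi(\rho_n)$ is bounded in $BV(\tor)$. Since $\Phi$ is a homeomorphism, a subsequence of $\rho_n$ converges a.e. As $W>0$ on $(0,1)$, the limit is of the form $1-\chi_E$, and $E$ has finite perimeter. The convergence of $B_n$ follows from the last term of \eqref{e:E}.

Under \eqref{e:conv}, $\Phi(\rho_n)\to\sigma_\kappa^{1d}(1-\chi_E)$ in $L^1$. Item 2 then follows from \eqref{e:sharp} and the lower semicontinuity of the total variation.
\end{proof}

The same bound holds without boundary conditions.

\begin{proposition}\label{p:local}
Let $\Omega$ be open, $\eps_n\to0$, and $(u_n,A_n)\in\A(\Omega)$ with $\rho_n\to1-\chi_E$ in $L^1_{\rm loc}(\Omega)$. Then $\liminf_n\E_{\eps_n}(u_n,A_n,\Omega)\ge\sigma_\kappa^{1d}P(E,\Omega)$.
\end{proposition}
\begin{proof}
We may assume that the energies are bounded, so that $\eps_n\|w_n\|_{L^2}^2$ is bounded. Testing \eqref{e:cal2} with $\eta\in C_c^\infty(\Omega;[0,1])$ gives
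\[
\E_{\eps_n}(u_n,A_n,\Omega)\ge\int\eta|\nabla\Phi(\rho_n)|-2\eps_n\|\nabla\eta\|_{L^2}\|w_n\|_{L^2}.
\]
The last term tends to zero. We conclude by lower semicontinuity, and then by taking the supremum over $\eta$.
\end{proof}

\section{Characterization of $\sigma_\kappa$}\label{s:char}
\begin{proof}[Proof of \eqref{e:formula}]
Proposition \ref{p:local} with $\Omega=Q_1$ gives $\sigma_\kappa\ge\sigma_\kappa^{1d}$. The pairs
\[
u_\eps=\rho_0(-x_1/\eps),\qquad A_\eps=\big(0,\kappa\eps v_0(-x_1/\eps)\big)
\]
are competitors in \eqref{e:cell} with energy at most $I(\rho_0,v_0)$. Hence $\sigma_\kappa=\sigma_\kappa^{1d}$, and \eqref{e:dual} completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:wall}]
Let $\Sigma=\R\times(0,L)$. We may assume that the energy in $\Sigma$ is finite. By \eqref{e:opt},
\[
(1-p^2)|\nabla\rho|^2+W=(1-p^2)|\nabla\rho-k(\rho)e_1|^2+\partial_1\Phi(\rho).
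\]
We insert this in \eqref{e:cal} and test with the function $\eta_R(x_1)$ which equals $1$ for $|x_1|\le R$, vanishes for $|x_1|\ge2R$, and is affine in between. Since $F\in L^2(\Sigma)$ is periodic in $x_2$ and $\|\eta_R'\|_{L^2}\to0$, the contribution of $\nabla\times F$ tends to $0$. Since $0\le\rho\le1$, the assumption on the averages gives $-\int_\Sigma\eta_R'\Phi(\rho)\to\Phi(1)L$. By monotone convergence,
\begin{equation}\label{e:deficit}
\E_1(u,A,\Sigma)-\sigma_\kappa^{1d}L=\int_\Sigma(1-p^2)|\nabla\rho-k(\rho)e_1|^2+|w-p\nabla^\perp\rho|^2+\tfrac12(h-H)^2\,dx .
\end{equation}
This proves the inequality, and the planar wall gives equality.

Conversely, suppose that \eqref{e:deficit} vanishes. Since $p<1$ on $(0,1)$, we have $\nabla\rho=k(\rho)e_1$ a.e.\ on $\{0<\rho<1\}$. On the complement both sides vanish a.e. So $\rho$ is a continuous function of $x_1$ alone, and it takes some value in $(0,1)$. On a maximal interval where $0<\rho<1$ we have $(\rho_0^{-1}(\rho))'=1$, that is $\rho=\rho_0(\cdot-c)$. This interval must therefore be $\R$. The other two squares show that $w$ and $h$ are those of the translated wall, and Lemma \ref{l:gauge} concludes the proof.
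\end{proof}

\section{$\Gamma$-$\limsup$ inequality}\label{s:limsup}
\begin{proof}[Proof of Theorem \ref{t:main}, item 3]
\emph{Step 1: reductions.} By mollification and the coarea formula, $E$ is a limit in $L^1$ and in perimeter of smooth open sets $E^j$, as in \cite[Theorem 3.42]{AFP}. Since $0<|E|<1$, there is a smooth periodic field $Y$ with $\int_E\operatorname{div}Y\neq0$. Moving $E^j$ along the flow of $Y$ for a time tending to zero, we can arrange that $|E^j|=|E|$. By a diagonal argument we may thus assume that $E$ is smooth, with components $E_1,\dots,E_K$. It also suffices to reach the bound $(\sigma_\kappa^{1d}+\xi)P(E,\tor)$ for a given $\xi>0$.

Multiply $\rho_0$ by a cut-off on $[-T,-T+1]$, and multiply $1-\rho_0$ and $v_0$ by a cut-off on $[T-1,T]$. This produces a smooth pair $(\tilde\rho,\tilde v)$ on $[-T,\infty)$ with $\tilde\rho(-T)=0$ and $(\tilde\rho,\tilde v)=(1,0)$ on $[T,\infty)$. Its energy on the two modified intervals is at most a constant times
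\[
\int_{-T}^{-T+1}\rho_0'^2+\rho_0^2+\rho_0^2v_0^2+(1-h_0)^2\,dt+\int_{T-1}^T\rho_0'^2+(1-\rho_0)^2+v_0^2+h_0^2\,dt,
\]
which tends to $0$ as $T\to\infty$. We fix $T$ such that $\int_{-T}^T\iota(\tilde\rho,\tilde v)\le\sigma_\kappa^{1d}+\xi$.

\emph{Step 2: the gauge invariant quantities.} Write $\eps=\eps_n$. Let $d$ be the signed distance to $\partial E$, negative in $E$. For small $\eps$, the sets $D_\ell=E_\ell\cap\{d<-T\eps\}$ are smooth and connected. On $\{d\ge-T\eps\}$ we define
\[
\rho=\tilde\rho(d/\eps),\qquad V=\eps^{-1}\tilde v(d/\eps)\nabla^\perp d,\qquad b=-\nabla\times V .
\]
There we have $h=\mu\eps^2b=-\mu\tilde v'(d/\eps)+O(\eps)$.

By assumption, $N=|E|/(2\pi\mu\eps^2)$ is an integer. Choose positive integers $N_\ell=|E_\ell|/(2\pi\mu\eps^2)+O(1)$ with sum $N$, and points $x_\ell\in D_\ell$. In $D_\ell$ we set $\rho=0$, $b=b_\ell$ and $V=\nabla^\perp\phi_\ell$, where
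\[
\Delta\phi_\ell=2\pi N_\ell\delta_{x_\ell}-b_\ell\quad\text{in }D_\ell,\qquad\partial_\nu\phi_\ell=\eps^{-1}\tilde v(-T)\quad\text{on }\partial D_\ell .
\]
The constant $b_\ell$ is fixed by the compatibility condition of this Neumann problem, which gives
\[
\mu\eps^2b_\ell=\frac{2\pi\mu\eps^2N_\ell-\mu\eps\tilde v(-T)\mathcal H^1(\partial D_\ell)}{|D_\ell|}=1+O(\eps).
\]
The tangential component of $V$ is continuous across $\partial D_\ell$. Hence $\nabla\times V=2\pi\sum_\ell N_\ell\delta_{x_\ell}-b$ on $\tor$, and in particular $\int_{\tor}b=2\pi N$.

\emph{Step 3: the pair $(u,A)$.} Extend these objects periodically to $\R^2\simeq\mathbb C$. By the Weierstrass theorem there is an entire function $\Theta$ whose zeros are exactly the points of $x_\ell+\Z^2$, with multiplicity $N_\ell$. Set
\[
u=\rho\,\frac\Theta{|\Theta|},\qquad\alpha A=\nabla^\perp\log|\Theta|-V .
\]
The singularities cancel, so $A\in L^2_{\rm loc}$. Moreover $\nabla\times(\alpha A)=b$ and $w=\rho V$. For $y\in\Z^2$, the quotient $\Theta(\cdot+y)/\Theta$ is entire and has no zeros, so it has a global logarithm. The imaginary part of this logarithm is a change of gauge from $(u,A)$ to its translate. Finally $\int_{Q_1}B=2\pi N/\alpha=\bext/\kappa$, so $(u,A)\in\A_\eps$.

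The convergence \eqref{e:conv} is clear from the construction. By \eqref{e:dens}, $e_\eps$ vanishes on $\{d>T\eps\}$, is $O(\eps)$ in each $D_\ell$, and equals $\eps^{-1}\iota(\tilde\rho,\tilde v)(d/\eps)+O(1)$ on $\{|d|<T\eps\}$. The coarea formula gives
\[
\E_\eps(u,A)\le(\sigma_\kappa^{1d}+\xi)P(E,\tor)+O(\eps).\qedhere
\]
\end{proof}

\section{Minimizers in the plane}\label{s:plane}
In this section $\eps=1$, so that
\[
G=\int_{\R^2}|\nabla\rho|^2+|w|^2+\tfrac{\mu^2}2b^2+\tfrac12(1-\rho^2)^2\,dx .
\]
Fix a smooth, radial, nonincreasing function $\eta$ with compact support and equal to $1$ near $0$, and let $\eta_R=\eta(\cdot/R)$. Since $b$ need not be integrable, the flux is defined as $\lim_{R\to\infty}\int\eta_Rb$. We have $\int\nabla^\perp\eta_R\cdot F\to0$ for every $F\in L^2(\R^2)$. Lemma \ref{l:null} with $q=1$ therefore shows that the flux exists whenever $G<\infty$.

More generally, let $p:[0,1]\to[0,1]$ be Borel and set $\gamma(s)=\int_s^12\tau p(\tau)\,d\tau$, so that $0\le\gamma(s)\le1-s^2$. Lemma \ref{l:null} with $q=p$ gives, on $\mathcal C_N$,
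\begin{equation}\label{e:degree}
\int2p(\rho)\nabla^\perp\rho\cdot w=2\pi N\gamma(0)-\int\gamma(\rho)b .
\end{equation}
For $p=1$, this and \eqref{e:dens} yield $\E_1=G-2\pi\mu N$.

\subsection{A relaxed radial problem}
Let $\mathcal R$ be the set of pairs $(f,m)$ of locally absolutely continuous functions on $(0,\infty)$ such that $0\le f\le1$, $m\ge0$, $m(0^+)=N$, and
\[
f',\quad1-f^2,\quad\beta:=-m'/r\quad\text{belong to }L^2(r\,dr).
\]
With $v=m/r$, we set
\[
\Grad(f,m)=\int_0^\infty\Big[f'^2+f^2v^2+\tfrac{\mu^2}2\beta^2+\tfrac12(1-f^2)^2\Big]r\,dr .
\]
For every pair in $\mathcal R$ we have $f(\infty)=1$, because $1-f$ is a radial $H^1$ function. If $\Grad<\infty$, then $m^2/r$ and $(m^2)'$ are integrable at infinity, so $m(\infty)=0$. In this case \eqref{e:ansatz} belongs to $\mathcal C_N$, has $w=fv\,e_\theta$ and $b=\beta$, and has energy $2\pi\Grad(f,m)$.

Let $\mathcal R^\uparrow\subset\mathcal R$ be the subset where $f$ is nondecreasing, and write $f(0)=f(0^+)$. On $\mathcal R^\uparrow$ we define
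\begin{equation}\label{e:J}
J(f,m)=Nf(0)^2+\int_0^\infty\Big[\psi(f',fv)+\tfrac{\mu^2}2\beta^2+\tfrac12(1-f^2)^2\Big]r\,dr,
\end{equation}
where $\psi(x,y)=2xy+(x-y)_+^2$. For $x,y\ge0$,
\begin{equation}\label{e:psi}
\psi(x,y)=\max_{0\le p\le1}\big\{(1-p^2)x^2+2pxy\big\},
\end{equation}
and for $x>0$ the maximum is attained at $p=\min\{1,y/x\}$. Thus $\psi$ is convex in $x$, $\psi\ge x^2$, and $\psi=x^2+y^2$ when $x\ge y$. For $y<0\le x$ we have $\psi(x,y)\ge\psi(x,0)$. So \eqref{e:J} also makes sense if $m$ changes sign, and then $J(f,m)\ge J(f,m_+)$.

The condition $\beta\in L^2(r\,dr)$ gives $|m-N|\le Cr$. Since $1-f^2\in L^2(r\,dr)$ is monotone, $r(1-f^2)\to0$. Hence
\begin{equation}\label{e:infty}
(1-f^2)m\to0\qquad\text{as }r\to\infty .
\end{equation}
Integrating the term $2ff'm$ by parts, we obtain a second expression:
\begin{equation}\label{e:J2}
J(f,m)=N+\int_0^\infty\Big[S^2+\tfrac12Z^2-\tfrac{1-\mu^2}2\beta^2\Big]r\,dr,\qquad S=(f'-fv)_+,\quad Z=1-f^2-\beta .
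\end{equation}

\begin{proposition}\label{p:relaxed}
The functional $J$ attains its minimum on $\mathcal R^\uparrow$. Every minimizer satisfies $f(0)=0$ and $f'>fv$ a.e.\ on $\{f>0\}$. In particular it satisfies $J(f,m)=\Grad(f,m)$.
\end{proposition}
\begin{proof}
\emph{Step 1: existence, and $\min J<N$.} Take $1-f^2=\beta=\delta\eta(r)$ with $\delta>0$ small. Then $m\ge N/2$ and $S=Z=0$, so $J<N$ by \eqref{e:J2}.

Along a minimizing sequence, $f_n'$, $\beta_n$ and $1-f_n^2$ are bounded in $L^2(r\,dr)$. Up to a subsequence, $(f_n,m_n)$ converges weakly in $H^1_{\rm loc}(0,\infty)$ to some $(f,m)\in\mathcal R^\uparrow$, and $m_n\to m$ locally uniformly on $[0,\infty)$. The integral in \eqref{e:J}, restricted to $(\delta,1/\delta)$, is lower semicontinuous by convexity. Near the origin, $\psi\ge2xy$ gives
\[
Nf_n(0)^2+\int_0^\delta\psi(f_n',f_nv_n)\,r\,dr\ge Nf_n(0)^2+\int_0^\delta(f_n^2)'m_n\,dr\ge f_n(\delta)^2\min_{[0,\delta]}m_n .
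\]
Letting $n\to\infty$ and then $\delta\to0$, we find that $(f,m)$ is a minimizer.

\emph{Step 2: variations of $m$.} From now on $(f,m)$ is any minimizer. For $\phi\in C_c^\infty(0,\infty)$ and $t\in\R$,
\[
J(f,m+t\phi)\ge J(f,(m+t\phi)_+)\ge J(f,m).
\]
Differentiating \eqref{e:J2} at $t=0$ gives $(1-f^2-\mu^2\beta)'=-2fS$. Hence $Z$ is locally absolutely continuous and
\begin{equation}\label{e:Z}
Z'=2(\mu^{-2}-1)ff'-2\mu^{-2}fS .
\end{equation}
The first term on the right is nonnegative because $\mu<1$.

\emph{Step 3: variations of $f$.} Since $0\le S\le f'$, we can define the continuous function
\[
X(r)=\int_0^r(S^2-f^2Z)\,\tau\,d\tau .
\]
Let $\phi$ be bounded with compact support in $(0,\infty)$, let $\zeta(r)=-\int_r^\infty\phi$, and set $f_t=fe^{t\zeta}$. If $f'+tf\phi\ge0$ a.e., then $f_t$ is nondecreasing and equals $f$ for large $r$, so $(f_t,m)\in\mathcal R^\uparrow$. We have $f_t'-f_tv=e^{t\zeta}(f'-fv+tf\phi)$. By \eqref{e:J2} and an integration by parts,
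\[
\frac d{dt}\Big|_{t=0}J(f_t,m)=2\int_0^\infty\big[\zeta(S^2-f^2Z)+fS\phi\big]r\,dr=2\int_0^\infty\phi\,(rfS-X)\,dr .
\]
Every $\phi\ge0$ is allowed for $t>0$, so $rfS\ge X$ a.e. If $\phi$ vanishes outside $\{f'>\delta\}$ for some $\delta>0$, small $t$ of both signs are allowed. Hence $rfS=X$ a.e.\ on $\{f'>0\}$. On $\{f'=0\}$ we have $S=0$. Altogether,
\begin{equation}\label{e:X}
rfS=X_+\ \text{ a.e.},\qquad f'=0\ \text{ a.e.\ on }\{X<0\}.
\end{equation}

\emph{Step 4: $X\ge0$.} Suppose that $(r_0,r_1)$ is a component of $\{X<0\}$. Then $X(r_0)=0$, also if $r_0=0$. On this interval $f$ is constant and $S=0$, so $Z$ is constant by \eqref{e:Z}, and $X'=-f^2Zr$. Since $X$ becomes negative, $f^2Z>0$. Then $X$ is decreasing and cannot return to zero, so $r_1=\infty$. This contradicts $Z\in L^2(r\,dr)$.

\emph{Step 5: $X>0$ on $\{f>0\}$.} Write $\{f>0\}=(r_*,\infty)$. On this interval $S=X/(rf)$ by \eqref{e:X} and Step 4. So $X$ is $C^1$ there, and
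\begin{equation}\label{e:X2}
X'=\frac{X^2}{rf^2}-rf^2Z .
\end{equation}
Suppose that $X(r_0)=0$ for some $r_0>r_*$. As $r_0$ is a minimum point, \eqref{e:X2} gives $Z(r_0)=0$. On any compact subinterval of $(r_*,\infty)$ containing $r_0$, \eqref{e:Z} gives $Z'\ge-CX$. Hence
\[
-Z(r)\le C\int_{r_0}^rX\quad\text{for }r>r_0,\qquad Z(r)\le C\int_r^{r_0}X\quad\text{for }r<r_0 .
\]
Integrating \eqref{e:X2} from $r_0$, we obtain on both sides of $r_0$
\[
0\le X(r)\le C'\Big|\int_{r_0}^rX\Big| .
\]
By Gronwall's lemma, $X\equiv0$ on $(r_*,\infty)$. Then $S=0$ there, $Z=0$ by \eqref{e:X2}, and $f'=0$ by \eqref{e:Z}. This forces $f\equiv1$ and $\beta\equiv0$, so $J(f,m)=N$, contradicting Step 1.

We have shown that $S>0$, that is $f'>fv$, a.e.\ on $\{f>0\}$. If $f(0)>0$, then $f'\ge f(0)m/r$ would not be integrable at $0$. So $f(0)=0$. Finally $\psi(f',fv)=f'^2+f^2v^2$ a.e., which gives $J=\Grad$.
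\end{proof}

\subsection{Symmetrization}
We use the P\'olya-Szeg\H o inequality and its equality case \cite{BZ} (see also \cite{BF}). If $0\le U\in H^1(\R^2)$ and $U^*$ is its symmetric decreasing rearrangement, then $U^*\in H^1(\R^2)$ and $\|\nabla U^*\|_{L^2}\le\|\nabla U\|_{L^2}$. If equality holds and $\nabla U^*\ne0$ a.e., then $U$ is a translate of $U^*$.

\begin{proposition}\label{p:sym}
For every $(u,A)\in\mathcal C_N$ there is $(f,m)\in\mathcal R^\uparrow$ such that $G(u,A)\ge2\pi J(f,m)$. If equality holds and $f'>fv>0$ a.e., then $(u,A)$ is gauge equivalent to a translate of \eqref{e:ansatz}.
\end{proposition}
\begin{proof}
\emph{Step 1: the radial pair.} Since $1-\rho\in H^1(\R^2)$, we can define $f$ by $1-f(|x|)=(1-\rho)^*(x)$. We regard $f$ also as a function on $\R^2$. The maps $\rho$ and $f$ push the Lebesgue measure forward to the same measure on $[0,1)$.

Consider the closed subspace of $L^2(\R^2)$ made of the functions $\phi(\rho)$, with $\phi$ Borel and $\phi(1)=0$. Let $\phi_0(\rho)$ be the orthogonal projection of $b$ onto it. We set
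\[
\tilde\beta=\phi_0(f),\qquad\tilde m(r)=N-\int_0^r\tilde\beta\,\tau\,d\tau,\qquad m=\tilde m_+ .
\]
Then $(f,m)\in\mathcal R^\uparrow$ and $|\beta|\le|\tilde\beta|$ a.e. By equimeasurability,
\begin{equation}\label{e:proj}
\int b^2=\int\tilde\beta^2+\int(b-\phi_0(\rho))^2,\qquad\int\gamma(\rho)b=\int\gamma(f)\tilde\beta
\end{equation}
for every $\gamma$ as in \eqref{e:degree}. These integrals are over $\R^2$.

\emph{Step 2: the weight.} Let $\mathcal Y$ be the Borel set of radii at which $f$ is differentiable with $f'>0$. As $f$ is monotone, it is injective on $\mathcal Y$, with a monotone inverse. We define a Borel function $p:[0,1]\to[0,1]$ by
\[
p(f(r))=\min\Big\{1,\frac{f(r)v(r)}{f'(r)}\Big\}\quad\text{for }r\in\mathcal Y,\qquad p=1\quad\text{outside }f(\mathcal Y).
\]
Then $p=1$ on $[0,f(0)]$ and $p(f)f'\tilde m=p(f)f'm$ a.e. By \eqref{e:psi},
\begin{equation}\label{e:choice}
(1-p(f)^2)f'^2+2p(f)f'fv=\psi(f',fv)\qquad\text{a.e.}
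\end{equation}

\emph{Step 3: the inequality.} Let $\Psi(s)=\int_s^1\sqrt{1-p^2}\,d\tau$. Completing the square and using \eqref{e:degree}, we get
\[
\int|\nabla\rho|^2+|w|^2=\int|\nabla\Psi(\rho)|^2+\int|w-p(\rho)\nabla^\perp\rho|^2+2\pi N\gamma(0)-\int\gamma(\rho)b .
\]
We rewrite the last two terms using \eqref{e:proj} and an integration by parts. The boundary term at infinity vanishes as in \eqref{e:infty}, and $\gamma(0)-\gamma(f(0))=f(0)^2$. Thus
\[
N\gamma(0)-\frac1{2\pi}\int\gamma(\rho)b=N\gamma(0)+\int_0^\infty\gamma(f)\tilde m'\,dr=Nf(0)^2+\int_0^\infty2p(f)f'fv\;r\,dr .
\]
Since $\int(1-\rho^2)^2=\int(1-f^2)^2$, combining these identities with \eqref{e:proj} and \eqref{e:choice} yields
\begin{multline}\label{e:gap}
G(u,A)-2\pi J(f,m)\ge\Big(\int|\nabla\Psi(\rho)|^2-\int|\nabla\Psi(f)|^2\Big)\\+\int|w-p(\rho)\nabla^\perp\rho|^2+\frac{\mu^2}2\int(b-\phi_0(\rho))^2 .
\end{multline}
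The function $\Psi$ is Lipschitz and nonincreasing, with $\Psi(1)=0$. Hence $\Psi(f)=(\Psi(\rho))^*$, and the bracket is nonnegative.

\emph{Step 4: equality.} Assume that $G(u,A)=2\pi J(f,m)$ and $f'>fv>0$ a.e. Then the three terms on the right of \eqref{e:gap} vanish, and $m=\tilde m$. Moreover $p(f)<1$ a.e., so $\nabla\Psi(f)\ne0$ a.e.\ and $\Psi$ is injective on $[f(0),1]$. By the equality case recalled above, $\rho=f(|x|)$ after a translation. The other two terms give $w=fv\,e_\theta$ and $b=\beta$. In particular $\Grad(f,m)<\infty$, and Lemma \ref{l:gauge} applies.
\end{proof}

\begin{proof}[Proof of Theorem \ref{t:vortex}]
\emph{Existence.} Let $(f,m)$ minimize $J$. By Propositions \ref{p:relaxed} and \ref{p:sym}, every $(u,A)\in\mathcal C_N$ satisfies
\[
G(u,A)\ge2\pi J(f,m)=2\pi\Grad(f,m).
\]
So the configuration \eqref{e:ansatz} minimizes $G$ on $\mathcal C_N$. In particular $(f,m)$ minimizes $\Grad$ on $\mathcal R$.

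\emph{Symmetry.} Replacing $(f,m)$ by $(\min\{|f|,1\},|m|)$ does not increase $\Grad$. Hence the pointwise constraints in $\mathcal R$ can be ignored, and every minimizer of $\Grad$ is a smooth solution on $(0,\infty)$ of
\[
f''+\frac{f'}r=f(v^2-1+f^2),\qquad\mu^2\Big(m''-\frac{m'}r\Big)=2f^2m .
\]
A nontrivial nonnegative solution of a linear homogeneous second order equation has no interior zero. So $f>0$ and $m>0$.

Now let $(u,A)$ be any minimizer of $G$. The pair given by Proposition \ref{p:sym} minimizes $J$ and realizes equality. By Proposition \ref{p:relaxed} and the above, it satisfies $f'>fv>0$ a.e. Thus $(u,A)$ has the form \eqref{e:ansatz}, up to a translation and a change of gauge.

\emph{Uniqueness.} It remains to see that $\Grad$ has only one minimizer. This is also covered by \cite{Mu}, but for minimizers there is a short argument. Stationarity under dilations of $r$ gives
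\[
\mu^2\int\beta^2\,r\,dr=\int(1-f^2)^2\,r\,dr .
\]
Stationarity under $f\mapsto f(1+t\eta_R)$ gives, as $R\to\infty$,
\[
\int(f'^2+f^2v^2)\,r\,dr=\int f^2(1-f^2)\,r\,dr .
\]
Hence every minimizer satisfies
\begin{equation}\label{e:virial}
\Grad(f,m)=\int_0^\infty(1-f^2)\,r\,dr .
\end{equation}
Let $(f_1,m_1)$ and $(f_2,m_2)$ be minimizers, and consider the pairs
\[
\big(\max\{f_1,f_2\},\min\{m_1,m_2\}\big),\qquad\big(\min\{f_1,f_2\},\max\{m_1,m_2\}\big).
\]
The sum of their energies is at most $\Grad(f_1,m_1)+\Grad(f_2,m_2)$. Indeed, the sum of the terms $f^2v^2$ does not increase, and the other terms are only permuted. So both pairs are minimizers. By \eqref{e:virial}, $\max\{f_1,f_2\}=\min\{f_1,f_2\}$, that is $f_1=f_2$. Since $\Grad$ is strictly convex in $m$, also $m_1=m_2$.
\end{proof}

\end{document}
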